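\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide,hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\upU}{U}
\DeclareMathOperator{\vol}{vol}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
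\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Symmetry breaking and unitary branching laws]{Symmetry breaking and unitary branching laws over non-archimedean local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G'\subseteq G$ be any pair of connected reductive $p$-adic groups and $\pi$ any irreducible unitary representation of $G$. We determine the support and the discrete part of the direct integral decomposition of $\pi|_{G'}$ in terms of symmetry breaking operators on the smooth vectors of $\pi$, by a condition on their exponents in Jacquet modules. In particular, every tempered smooth quotient of $\pi|_{G'}$ is weakly contained in the Hilbert space, and if $G'$ has compact center, every discrete series quotient is a direct summand. For orthogonal and unitary groups of arbitrary rank we find explicit constituents of $\pi|_{G'}$. This gives an operation on Langlands data which preserves unitarity, and it shows which relevant pairs of Arthur parameters contribute to the unitary branching law.
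\end{abstract}

\maketitle

\section*{Introduction}

Let $G'\subseteq G$ be connected reductive groups over a non-archimedean local field $\FF$ of characteristic zero. An irreducible unitary representation $\pi$ of $G$ poses two branching problems. The smooth one asks for the spaces
$$ \Hom_{G'}(\pi|_{G'},\tau) $$
of \emph{symmetry breaking operators}, which are only required to be defined on smooth vectors. The unitary one asks for the direct integral decomposition of the Hilbert space $\calH$ of $\pi$ under $G'$. Almost every constituent of the direct integral gives a symmetry breaking operator, but many such operators do not arise in this way. Passing from the first problem to the second is one of the purposes of Kobayashi's program \cite{Kob15}.

For $(G,G')=(\PGL(2,\EE),\PGL(2,\FF))$ with $\EE/\FF$ quadratic, Ciobotaru--Frahm \cite{CF23} classified the symmetry breaking operators between principal series. By computing norms they found direct summands in the restrictions of complementary series and Steinberg representations, and they proposed the unitary branching laws for this pair as a further application. In this paper we decide which symmetry breaking operators contribute to the unitary branching law, for all pairs $(G,G')$ and all $\pi$.

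\subsection*{Tempered and square-integrable symmetry breaking operators}

A point $\mu$ at infinity of the building of $G'$ defines a parabolic subgroup of the larger group $G$, with unipotent radical $N_\mu$. For a non-zero cocharacter $\lambda$ of $G'$ let $\pi^\lambda$ be the space of smooth vectors which vanish in the Jacquet module $\pi_{N_\mu}$ for every $\mu$ at an acute angle with $\lambda$. Let $\varpi$ be a uniformizer of $\FF$. We call a symmetry breaking operator $A:\pi\to\tau$ \emph{tempered} resp.\ \emph{square-integrable} if, for every $\lambda$, all eigenvalues of $\lambda(\varpi)$ on the image of $A(\pi^\lambda)$ in the normalized Jacquet module of $\tau$ along $\lambda$ have absolute value $\leq1$ resp.\ $<1$ (see Definition~\ref{def:Tempered}). These conditions do not involve the inner product of $\pi$.

\begin{thmalph}[see Theorem~\ref{thm:Main}]\label{thm:IntroA}
Let $\pi$ be an irreducible unitary representation of $G$.
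\begin{enumerate}
\item An irreducible smooth representation $\tau$ of $G'$ which admits a non-zero tempered symmetry breaking operator $\pi\to\tau$ is unitarizable. The support of the direct integral decomposition of $\calH|_{G'}$ is the closure of the set of these $\tau$.
\item The multiplicity of $\tau$ as a direct summand of $\calH|_{G'}$ equals the dimension of the space of square-integrable symmetry breaking operators $\pi\to\tau$.
\end{enumerate}
\end{thmalph}

Neither $\pi$ nor $\tau$ has to be tempered, and $G'$ need not be spherical. For tempered $\tau$ the condition on $A$ is automatic.

\begin{thmalph}[see Corollary~\ref{cor:Tempered}]\label{thm:IntroB}
If $\tau$ is irreducible and tempered and $\Hom_{G'}(\pi|_{G'},\tau)\neq0$, then $\tau$ is weakly contained in $\calH|_{G'}$. If $G'$ has compact center and $\tau$ is a discrete series representation, its multiplicity as a direct summand of $\calH|_{G'}$ equals $\dim\Hom_{G'}(\pi|_{G'},\tau)$.
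\end{thmalph}

\subsection*{Non-tempered constituents}

The non-tempered summands in \cite{CF23} come from a kernel supported at one point. This mechanism works in general. Write an irreducible representation of $G'$ as the Langlands subrepresentation $L(\theta)$ of $\Ind_{P_e'}^{G'}\theta$, where $\theta$ is tempered up to a real exponent $e$. The vector $e$ also defines a parabolic subgroup $P_e=M_eN_e$ of $G$, and $P_e'=P_e\cap G'$.

\begin{thmalph}[see Theorem~\ref{thm:ClosedOrbit} and Corollary~\ref{cor:RankOne}]\label{thm:IntroC}
If $\theta\otimes\delta_{P_e'}^{1/2}$ is a quotient of the Jacquet module $\pi_{N_e}$ restricted to $M_e\cap G'$, then $L(\theta)$ is unitarizable and weakly contained in $\calH|_{G'}$. If $G'$ is semisimple of split rank one, all non-tempered representations in the support arise in this way, and they are direct summands.
\end{thmalph}

\subsection*{Application: Orthogonal and unitary groups}

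Let $(G,G')$ be $(\SO(V),\SO(V'))$ or $(\upU(V),\upU(V'))$, where $V'\subseteq V$ is non-degenerate of codimension one. Write $L(\rho_1,x_1;\dots;\rho_k,x_k;\pi_0)$ for the representation with tempered Langlands data $\rho_i$, $\pi_0$ and exponents $x_1>\dots>x_k>0$.

\begin{thmalph}[see Theorem~\ref{thm:Classical}]\label{thm:IntroD}
Suppose that $\pi=L(\rho_1,x_1;\dots;\rho_k,x_k;\pi_0)$ is unitary, that $x_j>\frac12$, and that the isotropic flag of the first $j$ blocks lies in $V'$. Let $\pi_j$ be the representation obtained by deleting these blocks. Then for every irreducible tempered smooth quotient $\tau_0$ of the restriction of $\pi_j$,
$$ \tau=L(\rho_1,x_1-\tfrac12;\dots;\rho_j,x_j-\tfrac12;\tau_0) $$
is unitarizable and weakly contained in $\calH|_{G'}$. If $\tau_0$ is square-integrable, $\tau$ is a direct summand.
\end{thmalph}

The unitarity of $\tau$ is an analog for classical groups of Bernstein's theorem that the highest shifted derivative preserves unitarity for $\GL(n)$ \cite{Ber84}.

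Gan--Gross--Prasad \cite{GGP20} introduced \emph{relevant} pairs of Arthur parameters to describe the smooth branching law for non-tempered representations. Chen--Chong--Wang \cite{CCW26} recently proved that the $L$-packet of a relevant pair contains a distinguished member. With their theorem as an input, we single out the relevant pairs which occur in the unitary branching law. Here $S_b$ is the $b$-dimensional irreducible representation of Arthur's $\mathrm{SL}(2)$, and $S_0=0$.

\begin{thmalph}[see Corollary~\ref{cor:Arthur}]\label{thm:IntroE}
Let $(\psi,\psi')$ be a relevant pair with $\psi=\bigoplus_b\phi_b\boxtimes S_b$. Its Vogan $L$-packet contains a pair $(\pi,\tau)$ with $\tau$ weakly contained in $\calH|_{G'}$ if and only if $\psi'=\phi'\oplus\bigoplus_b\phi_b\boxtimes S_{b-1}$ with $\phi'$ tempered.
\end{thmalph}

\subsection*{Relation to previous work and outlook}

For tempered representations and strongly tempered pairs, the agreement of the smooth and the unitary branching law is known from work of Waldspurger, Sakellaridis--Venkatesh \cite[Section 6]{SV17} and Beuzart-Plessis \cite{BP20}. It rests on integrals of matrix coefficients, which in general diverge in our situation. For $\GL(n)$, restrictions of unitary representations were described by Venkatesh \cite{Ven05}, following a conjecture of Clozel \cite{Clo04}. According to \cite[Introduction]{GGP20}, Hendrickson extended this to classical groups, and that line of work concerns the unipotent type of the constituents rather than which representations occur. Discrete components of complementary series of $\SO(n,1)$ were found by Speh--Venkataramana \cite{SpV11}.

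Theorem~\ref{thm:IntroA} is modeled on Casselman's criterion and its relative version by Kato--Takano \cite{KT10}. The proof rests on an orthogonal decomposition of $\pi$ indexed by points of the building of $G'$ (Proposition~\ref{prop:Decomposition}). It uses the idempotents of Schneider--Stuhler \cite{SS97}, and it was suggested by the support projections of convex subcomplexes of Meyer--Solleveld \cite{MS10}. The step from polynomial growth to weak containment is Shnol's argument for Schr\"odinger operators \cite{Shn57}. The opposite step follows Bernstein \cite{Ber88}.

We do not compute the spectral measure on the continuous part. Also, Theorem~\ref{thm:IntroA} takes the smooth symmetry breaking operators as its input, so it yields an explicit list only where these are understood. Sections~\ref{sec:SBOs}--\ref{sec:ClosedOrbit} and Theorem~\ref{thm:IntroD} do not use the local Langlands correspondence. Theorem~\ref{thm:IntroE} depends on it and on \cite{CCW26}.

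\subsection*{Notation}

We identify groups with their $\FF$-points, and $q=|\varpi|^{-1}$. The letter $\pi$ stands for the admissible representation on the smooth vectors of $\calH$. For a compact subgroup $K$ we write $e_K$ for the average over $K$. For a unipotent subgroup $N$ let $\pi(N)$ be the kernel of $\pi\to\pi_N$. It consists of the vectors killed by $e_K$ for some compact open $K\subseteq N$. Parabolic induction is normalized. The \emph{support} of $\calH|_{G'}$ is the closed set of irreducible unitary representations weakly contained in it.

\section{Symmetry breaking operators and their exponents}\label{sec:SBOs}

\subsection{Buildings}

Let $\calB$ and $\calB'$ be the extended Bruhat--Tits buildings of $G$ and $G'$. Fix a rational Weyl group invariant inner product $\langle\cdot,\cdot\rangle$ on the cocharacters of a maximal split torus of $G$. It makes $\calB$ a locally compact CAT(0) space with a proper isometric action of $G$. By Landvogt \cite[Theorem 2.2.1]{Lan00} there is a $G'$-equivariant embedding $\calB'\to\calB$ which maps the apartment of each maximal split torus of $G'$ affinely into the apartment of a maximal split torus of $G$ containing it. We regard $\calB'$ as a closed convex subset of $\calB$.

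Fix a maximal split torus $S'$ of $G'$ and a minimal parabolic subgroup $P_0'\supseteq S'$ of $G'$, with modulus character $\delta$. Let $X=X_*(S')\otimes\RR$ and let $C\subseteq X$ be the closed dominant cone. Choose a special point $o$ in the apartment $o+X$. Its stabilizer $K_o\subseteq G'$ is compact and open, and $\calB'=K_o\cdot(o-C)$. Put $|x|=d(o,x)$. For a cocharacter $\lambda$ of $S'$, the element $\lambda(\varpi)$ acts on the apartment as translation by $-\lambda$.

A non-zero $\lambda\in X$ gives a point of the boundary $\partial\calB'$, the end of the ray $o+\RR_{\geq0}\lambda$. Any two boundary points are simultaneously $G'$-conjugate to points of this form, which defines the angle $\angle(\mu,\lambda)$ between them. The stabilizer of $\mu\in\partial\calB'$ in $G$ is a parabolic subgroup $P_\mu$ with unipotent radical $N_\mu$. For $\lambda\in X$, the group $N_\lambda$ is generated by the root groups of $G$ with $\langle\alpha,\lambda\rangle>0$, and $P_\lambda=M_\lambda N_\lambda$ with $M_\lambda$ the centralizer of $\lambda$. A prime denotes intersection with $G'$. We use the following standard facts (see \cite[Part II]{BH99}).
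\begin{enumerate}[(B1)]
\item If $d(p,x),d(p,y)\leq T$, $D=d(x,y)$, and $z\in[x,y]$ has distance $s$ from $x$, then $d(p,z)^2\leq T^2-s(D-s)$. In particular $|z|<\max(|x|,|y|)$ if $z\neq x,y$.
\item If the ray $[x,\lambda)$ passes through $o\neq x$ and $\angle(\mu,\lambda)<\frac\pi2$, then $|z|<|x|$ for all $z\neq x$ close to $x$ on the ray $[x,\mu)$.
\item The Busemann function of $\lambda$ is $1$-Lipschitz and has slope $-1$ along rays to $\lambda$. Its asymptotic slope along a ray to $\mu$ is $-\cos\angle(\mu,\lambda)$.
\end{enumerate}

\subsection{Exponents}

Let $\tau$ be a smooth representation of $G'$ of finite length and $\lambda\neq0$ a cocharacter of $S'$. Put $a=\lambda(\varpi)$ and $\delta_\lambda=\delta_{P_\lambda'}(a)$, and let $r_\lambda(\tau)$ be the normalized Jacquet module with respect to $P'_\lambda$. We recall three results of Casselman (see \cite[Section 4]{Cas95} and \cite[Section III]{Wal03}).
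\begin{enumerate}[(J1)]
\item There is a surjection $v\mapsto\overline v$ from $\tau^\vee$ onto $r_\lambda(\tau)^\vee$ such that $\delta_\lambda^{-n/2}\langle\tau(a^n)w,v\rangle=\langle a^n\overline w,\overline v\rangle$ for large $n$, where $\overline w$ is the image of $w\in\tau$ in $r_\lambda(\tau)$.
\item There are arbitrarily small compact open $K'\subseteq G'$ for which the operators $T_t=\delta(t)^{-1/2}e_{K'}\tau(t)e_{K'}$, with $t=\lambda(\varpi)$ and $\lambda\in C$, satisfy $T_tT_{t'}=T_{tt'}$. The map $\tau^{K'}\to r_\lambda(\tau)$ intertwines $T_a$ with $a$, and its kernel is the generalized null space of $T_a$.
\item If $\tau$ is irreducible and tempered, all eigenvalues of $a$ on $r_\lambda(\tau)$ have absolute value $\leq1$. The inequality is strict if $\tau$ is square-integrable modulo the center and $\lambda$ is not central.
\end{enumerate}

For $0\neq\lambda\in X$ put
$$ \pi^\lambda=\bigcap_{\mu\in\partial\calB',\ \angle(\mu,\lambda)<\pi/2}\pi(N_\mu). $$
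This subspace is stable under $P'_\lambda$.

\begin{definition}\label{def:Tempered}
Let $\tau$ have finite length. An operator $A\in\Hom_{G'}(\pi|_{G'},\tau)$ is \emph{tempered} resp.\ \emph{square-integrable} if for every cocharacter $\lambda\neq0$ of $S'$, all eigenvalues of $\lambda(\varpi)$ on the image of $A(\pi^\lambda)$ in $r_\lambda(\tau)$ have absolute value $\leq1$ resp.\ $<1$.
\end{definition}

\section{An orthogonal decomposition along the building}\label{sec:Decomposition}

Fix an integer $r\geq1$. For $x\in\calB$ let $U_x\subseteq G$ be the compact open subgroup of level $r$ attached to the facet of $x$ in \cite[Section I.2]{SS97}. These groups have the following properties. We have $U_{gx}=gU_xg^{-1}$, and $U_z\supseteq U_x$ for $z$ close to $x$. For fixed $x$ they form a neighborhood basis of $1$ as $r\to\infty$. If $z$ moves in an apartment along a ray to $\mu$, and $\overline P_\mu$ is the opposite parabolic subgroup given by this apartment, then
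\begin{equation}\label{eq:Iwahori}
U_z=(U_z\cap N_\mu)(U_z\cap\overline P_\mu),
\end{equation}
where the first factor increases and exhausts $N_\mu$, while the second decreases. Put $e_x=\pi(e_{U_x})$. It is the orthogonal projection onto the finite-dimensional space $V_x=\pi^{U_x}$.

\begin{lemma}\label{lem:Idempotents}
Let $x,y\in\calB'$ and $\mu\in\partial\calB'$.
\begin{enumerate}
\item For $w\in\pi$ the set $\{z\in\calB':e_zw\neq0\}$ is closed.
\item For $z\in[x,y]$ we have $e_ye_x=e_ye_ze_x$.
\item A vector $w\in V_x$ lies in $\pi(N_\mu)$ if and only if $e_zw=0$ for some $z\in[x,\mu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds since $U_z\supseteq U_x$ for $z$ near $x$. For $z\in[x,\mu)$, \eqref{eq:Iwahori} gives $e_ze_x=e_{U_z\cap N_\mu}e_x$, which proves (3). If the ray passes through $z$ and then $y$, we have $U_z\cap N_\mu\subseteq U_y$, and (2) follows.
\end{proof}

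For $R\geq0$ and $x\in\calB'$ define
$$ W_R=\sum_{z\in\calB',\ |z|\leq R}V_z,\qquad Q_x=\{w\in V_x:\ w\perp V_z\mbox{ for all }z\in\calB'\mbox{ with }|z|<|x|\}. $$
A ball meets finitely many facets, so $W_R$ is finite-dimensional. Clearly $Q_{kx}=\pi(k)Q_x$ for $k\in K_o$.

\begin{proposition}\label{prop:Decomposition}
\begin{enumerate}
\item $W_R$ is the orthogonal direct sum of the spaces $Q_x$, $|x|\leq R$.
\item The number of $y\in C$ with $|y|\leq R$ and $Q_{o-y}\neq0$ is bounded by a polynomial in $R$.
\item For $0\neq y\in C$ we have $Q_{o-y}\subseteq\pi^y$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) If $|x|\neq|y|$, then $Q_x\perp Q_y$ by definition. If $|x|=|y|$ and $x\neq y$, the midpoint $z$ satisfies $|z|<|x|$ by (B1). So $e_yw=e_ye_zw=0$ for $w\in Q_x$, and again $Q_x\perp Q_y$.

Now let $0\neq w\in W_R$. By Lemma~\ref{lem:Idempotents}~(1) there is a point $x$ with $e_xw\neq0$ and $|x|$ minimal, and $|x|\leq R$. We claim that $e_xw\in Q_x$. Let $|y|<|x|$, and choose $z\neq x$ on $[x,y]$ so close to $x$ that $U_z\supseteq U_x$. Then $|z|<|x|$, so $e_zw=0$ and
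$$ e_ye_xw=e_ye_ze_xw=e_ye_zw=0. $$
This proves the claim. As $\langle w,e_xw\rangle\neq0$, no non-zero vector in $W_R$ is orthogonal to all $Q_x$ with $|x|\leq R$.

(2) The intersection of a facet of $\calB$ with $o+X$ is convex, and $V_x$ is constant on it. Hence $Q_x\neq0$ is only possible at the unique point of this intersection nearest to $o$, if there is one. These intersections form a locally finite partition of $o+X$ which is invariant under a lattice of translations.

(3) The ray from $x=o-y$ in the direction $y$ passes through $o$. If $\angle(\mu,y)<\frac\pi2$, then (B2) gives $z\in[x,\mu)$ with $|z|<|x|$. So $e_z$ kills $Q_x$, and Lemma~\ref{lem:Idempotents}~(3) applies.
\end{proof}

\section{Growth of symmetry breaking operators}\label{sec:Growth}

Let $\pi^{-\infty}\supseteq\calH$ be the space of all antilinear functionals on $\pi$. The orthogonal projection $p_W$ onto a finite-dimensional subspace $W\subseteq\pi$ extends to $\pi^{-\infty}$, and
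$$ \|p_Wu\|=\sup\{|u(w)|:w\in W,\ \|w\|\leq1\}. $$
Write $p_R=p_{W_R}$. Let $\tau^h$ be the space of smooth antilinear functionals on $\tau$. A symmetry breaking operator $A:\pi\to\tau$ has the adjoint $A^*:\tau^h\to\pi^{-\infty}$, $v\mapsto v\circ A$. Its image is isomorphic to $A(\pi)^h$.

\subsection{The upper bound}

We first reduce to finitely many directions.

\begin{lemma}\label{lem:Cones}
The set $C\smallsetminus\{0\}$ is a finite union of cones $\sum_{i=1}^l\RR_{>0}\lambda_i$, with linearly independent cocharacters $\lambda_i\in C$, such that $\pi^y\subseteq\pi^{\lambda_i}$ for all $y$ in the cone and all $i$.
\end{lemma}

\begin{proof}
The roots of $G$ cut $X$ into finitely many rational polyhedral cones. Choose a finite set $\Xi\subseteq X$ of non-zero rational vectors such that each of these closed cones is generated by the elements of $\Xi$ it contains. Subdivide $C$ into rational simplicial cones on none of which a form $\langle\nu,\cdot\rangle$, $\nu\in\Xi$, takes both signs. We take the relative interiors of their non-zero faces.

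Let $y$ lie in such a cone and let $\angle(\mu,\lambda_i)<\frac\pi2$. By the Bruhat decomposition, $\mu=p\mu_0$ with $p\in P_0'$ and $\mu_0\in X$. Since $p$ fixes the boundary points $\lambda_i$ and $y$, we have $\langle\mu_0,\lambda_i\rangle>0$. Now $\mu_0$ is a positive combination of vectors $\nu\in\Xi$ with $N_\nu\subseteq N_{\mu_0}$. One of them satisfies $\langle\nu,\lambda_i\rangle>0$, and hence $\langle\nu,y\rangle>0$. Thus $\angle(p\nu,y)<\frac\pi2$ and $\pi^y\subseteq\pi(N_{p\nu})\subseteq\pi(N_\mu)$.
\end{proof}

\begin{proposition}\label{prop:UpperBound}
Let $u=A^*v$ with $v\in\tau^h$, and let the level $r$ be arbitrary. If $A$ is tempered, $\|p_Ru\|$ grows at most polynomially in $R$. If $A$ is square-integrable, $\|p_Ru\|$ is bounded.
\end{proposition}

\begin{proof}
Fix one of the cones of Lemma~\ref{lem:Cones}. For $y=\sum c_i\lambda_i$ in it put $x=o-y$ and $t=\prod\lambda_i(\varpi)^{\lfloor c_i\rfloor}$. The points $t^{-1}x$ stay in a bounded set. So there is a compact open subgroup $K\subseteq G$, independent of $y$, which fixes $t^{-1}x$ and fixes $V_{t^{-1}x}$ pointwise. In particular
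\begin{equation}\label{eq:OrbitSize}
\#(K_o\cdot x)\leq[K_o:K_o\cap tKt^{-1}]=O(\delta(t)^{-1}).
\end{equation}
Choose $K'\subseteq K\cap G'$ as in (J2), fixing the finitely many vectors $k^{-1}v$, $k\in K_o$.

A unit vector in $Q_x$ has the form $\pi(t)w$ with $w\in\pi^K$ of norm one. By Proposition~\ref{prop:Decomposition}~(3), Lemma~\ref{lem:Cones} and the $S'$-stability of $\pi^y$, we have $w\in\pi^{\lambda_i}$ for all $i$. Suppose that $A$ is tempered. By (J2), $Aw$ lies in the subspace $E\subseteq\tau^{K'}$ on which all eigenvalues of the commuting operators $T_{\lambda_i(\varpi)}$ have absolute value $\leq1$. Both $E$ and $\pi^K$ are finite-dimensional and independent of $y$. So for some $d$, and uniformly in $y$, $w$ and $k\in K_o$,
$$ |u(\pi(kt)w)|=\delta(t)^{1/2}\,|(k^{-1}v)(T_tAw)|=O\big(\delta(t)^{1/2}(1+|y|)^d\big). $$
Together with \eqref{eq:OrbitSize} this gives
$$ \sum_{z\in K_o\cdot x}\|p_{Q_z}u\|^2=O\big((1+|y|)^{2d}\big). $$
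If $A$ is square-integrable, the eigenvalues have absolute value $<1$, and the bound improves to $O(q^{-\varepsilon|y|})$ for some $\varepsilon>0$. Now sum over $y$, using Proposition~\ref{prop:Decomposition}~(1) and (2).
\end{proof}

\subsection{Test vectors}

For the converse we show that vectors in $\pi^\lambda$ have almost orthogonal translates under $N'_\lambda$.

\begin{proposition}\label{prop:TestVectors}
Let $\lambda\neq0$ be a cocharacter of $S'$, $a=\lambda(\varpi)$ and $w\in\pi^\lambda$.
\begin{enumerate}
\item The function $n\mapsto\langle\pi(n)w,w\rangle$ on $N_\lambda'$ has compact support.
\item For every compact open $K'\subseteq G'$, the sequence $w_m=\delta_\lambda^{-m/2}e_{K'}\pi(a^m)w$, $m\geq1$, is bounded in $\calH$ and tends to $0$ weakly.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Choose $r$ such that $w\in V_o$. Suppose that $n_j\in N'_\lambda$ leaves every compact set and $\langle\pi(n_j)w,w\rangle\neq0$. Put $y_j=n_jo$ and $D_j=|y_j|$, so that $D_j\to\infty$. Since $\pi(n_j)w\in V_{y_j}$, we have $e_{y_j}w\neq0$. Hence $e_zw\neq0$ for all $z\in[o,y_j]$ by Lemma~\ref{lem:Idempotents}~(2). A subsequence of these segments converges to a ray $[o,\mu)$. By Lemma~\ref{lem:Idempotents}~(1) and (3), $w\notin\pi(N_\mu)$. We obtain a contradiction by showing that $\angle(\mu,\lambda)<\frac\pi2$.

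In a faithful representation of $G'$ we have $\log\|n_j\|=O(D_j)$. So $a^mn_ja^{-m}\in K_o$ as soon as $m$ exceeds a fixed multiple of $D_j$. Thus there is $c>0$ such that, for large $j$, the element $n_j$ fixes the point $p_j\in[o,\lambda)$ at distance $T_j=cD_j$ from $o$. Then also $d(p_j,y_j)=T_j$. For $z\in[o,y_j]$ with $|z|\leq D_j/2$, (B1) gives $d(p_j,z)^2\leq T_j^2-|z|D_j/2$, hence $d(p_j,z)\leq T_j-|z|/(4c)$. The Busemann function $b$ of $\lambda$ with $b(o)=0$ therefore satisfies
$$ b(z)\leq b(p_j)+d(p_j,z)\leq-|z|/(4c). $$
In the limit this holds on all of $[o,\mu)$. By (B3), $\cos\angle(\mu,\lambda)\geq1/(4c)$.

(2) Put $N_m=a^{-m}(K'\cap N'_\lambda)a^m$. Its volume is a constant multiple of $\delta_\lambda^{-m}$. By (1),
$$ \|e_{K'}\pi(a^m)w\|^2\leq\|e_{N_m}w\|^2=\frac1{\vol(N_m)}\int_{N_m}\langle\pi(n)w,w\rangle\,dn=O(\delta_\lambda^m), $$
so the sequence is bounded. Next, $w$ is killed by $e_J$ for a compact open subgroup $J\subseteq N_\lambda$. The groups $a^mJa^{-m}$ shrink to $1$. So $w_m$ is orthogonal to any given smooth vector for large $m$, and weak convergence follows.
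\end{proof}

\section{The unitary branching law}\label{sec:Main}

\begin{proposition}\label{prop:Shnol}
Let $Y\subseteq\pi^{-\infty}$ be a smooth $G'$-subrepresentation of finite length.
\begin{enumerate}
\item Suppose that $\|p_Ru\|$ grows at most polynomially for all $u\in Y$ and all levels $r$. Then every irreducible subquotient of $Y$ is unitarizable and weakly contained in $\calH|_{G'}$.
\item Suppose that $\|p_Ru\|$ is bounded for all $u\in Y$ and all $r$. Then $Y$ embeds $G'$-equivariantly into $\calH$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $g\in G'$ and $R\geq c=|go|$ we have
\begin{equation}\label{eq:Sandwich}
W_{R-c}\subseteq\pi(g)W_R\subseteq W_{R+c},
\end{equation}
and the same holds for $g^{-1}$.

(1) Let $\sigma$ be an irreducible subquotient, and let $Y_1\subseteq Y$ be minimal among the subrepresentations having $\sigma$ as a subquotient. Then $Y_1$ has a unique maximal subrepresentation, with quotient $\sigma$. Pick $u\in Y_1$ outside of it, so that $u$ generates $Y_1$. Choose $r$ with $p_0u\neq0$. The function $h(R)=\|p_Ru\|^2$ is positive, non-decreasing and of polynomial growth. Hence there are $R_j\geq j$ with $h(R_j+j)/h(R_j-j)\to1$.

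The vector $gp_Ru$ is the projection of $gu$ onto $\pi(g)W_R$. By \eqref{eq:Sandwich}, for large $R$,
$$ \|gp_Ru-p_R(gu)\|^2\leq\|p_{R+c}(gu)\|^2-\|p_{R-c}(gu)\|^2\leq h(R+2c)-h(R-2c). $$
So the linear maps $I_j=h(R_j)^{-1/2}p_{R_j}:Y_1\to\pi$ satisfy $\|I_j(gu)-gI_ju\|\to0$ for all $g\in G'$, and $\|I_ju\|=1$. All vectors $I_ju$ are fixed by one open subgroup of $K_o$. After passing to a subsequence, the functions $g\mapsto\langle gI_ju,I_ju\rangle$ therefore converge locally uniformly. It follows that $B(u',u'')=\lim\langle I_ju',I_ju''\rangle$ exists on $Y_1$ and is a positive semidefinite $G'$-invariant form with $B(u,u)=1$.

The quotient of $Y_1$ by the radical of $B$ is unitarizable of finite length, hence semisimple. It is therefore equal to $\sigma$. Its matrix coefficient $B(gu,u)$ is a locally uniform limit of positive definite matrix coefficients of $\calH|_{G'}$, so $\sigma$ is weakly contained in $\calH|_{G'}$.

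(2) The limit $pu=\lim_Rp_Ru$ exists in $\calH$. It is the unique vector in the closure of $\bigcup_RW_R$ which agrees with $u$ on $\bigcup_RW_R$. This union is $G'$-stable by \eqref{eq:Sandwich}, so $p$ is equivariant. Choose a compact open $K'\subseteq G'$ with non-zero fixed vectors in every irreducible subquotient of $Y$. For large $r$ the map $p_0$ is injective on the finite-dimensional space $Y^{K'}$. Then $\ker p$ has no $K'$-fixed vectors, so it is zero.
\end{proof}

\begin{theorem}\label{thm:Main}
Let $\pi$ be an irreducible unitary representation of $G$.
\begin{enumerate}
\item If $A:\pi\to\tau$ is a tempered symmetry breaking operator, with $\tau$ of finite length, every irreducible subquotient of $A(\pi)$ is unitarizable and weakly contained in $\calH|_{G'}$. If $A$ is square-integrable, then $A(\pi)$ is semisimple and its completion is a direct summand of $\calH|_{G'}$.
\item Almost every $\tau$ in the direct integral decomposition of $\calH|_{G'}$ admits a non-zero tempered operator $\pi\to\tau$. The support is the closure of the set of all irreducible $\tau$ admitting such an operator.
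\item For irreducible $\tau$, the multiplicity of $\tau$ as a direct summand of $\calH|_{G'}$ and the dimension of the space of square-integrable operators $\pi\to\tau$ are equal in $\mathbb N\cup\{\infty\}$. If they are finite, the square-integrable operators are exactly those which extend continuously to $\calH$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Apply Propositions~\ref{prop:UpperBound} and \ref{prop:Shnol} to $Y=A^*(\tau^h)\simeq A(\pi)^h$. Note that $\sigma^h\simeq\sigma$ for unitarizable $\sigma$.

(2) Write $\calH|_{G'}=\int^\oplus\tau\,\widehat\otimes\,\calK_\tau\,d\nu(\tau)$ with multiplicity spaces $\calK_\tau$. The smooth representation $\pi$ has countable dimension. So, as in \cite{Ber88}, the decomposition is given on $\pi$ by $G'$-equivariant maps $A_\tau:\pi\to\tau\otimes\calK_\tau$, defined and non-zero for almost all $\tau$, with $\|w\|^2=\int\|A_\tau w\|^2\,d\nu(\tau)$. For $w\in\pi^\lambda$ and $w_m$ as in Proposition~\ref{prop:TestVectors},
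$$ \int\sum_{m\geq1}m^{-2}\|A_\tau w_m\|^2\,d\nu(\tau)=\sum_{m\geq1}m^{-2}\|w_m\|^2<\infty. $$
Hence $\|A_\tau w_m\|=O(m)$ for almost all $\tau$. Only countably many $\lambda$, $w$ and $K'$ are needed, so this holds for all of them outside one null set. Compose $A_\tau$ with a continuous functional on $\calK_\tau$ to get $A\neq0$. Then
$$ \delta_\lambda^{-m/2}\langle\tau(a^m)Aw,v\rangle=O(m)\qquad(w\in\pi^\lambda,\ v\in\tau^\vee), $$
and $A$ is tempered by (J1). So the support, which is the support of $\nu$, lies in the closure of the set in question. The reverse inclusion follows from (1).

(3) If $A_1,\dots,A_k:\pi\to\tau$ are square-integrable and linearly independent, then $\bigoplus A_i:\pi\to\tau^{\oplus k}$ is square-integrable and surjective. By (1) the multiplicity is at least $k$. Conversely, suppose that $\tau$ is unitary and $A$ extends continuously to $\calH$. By Proposition~\ref{prop:TestVectors}~(2),
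$$ \delta_\lambda^{-m/2}\langle\tau(a^m)Aw,v\rangle\to0\qquad(w\in\pi^\lambda,\ v\in\tau^\vee), $$
so $A$ is square-integrable by (J1). The multiplicity is the dimension of the space of such continuous operators, and both assertions follow.
\end{proof}

\begin{corollary}\label{cor:Tempered}
Every irreducible tempered quotient of the smooth representation $\pi|_{G'}$ is weakly contained in $\calH|_{G'}$. If $G'$ has compact center, a discrete series representation $\tau$ is a direct summand of $\calH|_{G'}$ with multiplicity $\dim\Hom_{G'}(\pi|_{G'},\tau)$.
\end{corollary}

\begin{proof}
By (J3), every operator $\pi\to\tau$ is tempered in the first case and square-integrable in the second.
\end{proof}

\section{Symmetry breaking operators supported on a closed orbit}\label{sec:ClosedOrbit}

For $0\neq e\in X$ let $\chi_e$ be the positive character of $M_e'$ with $\chi_e(\lambda(\varpi))=q^{\langle e,\lambda\rangle}$ for all cocharacters $\lambda$ of $S'$. Let $\theta=\theta_0\otimes\chi_e$ with $\theta_0$ an irreducible tempered representation of $M_e'$. By the Langlands classification, $\Ind_{P_e'}^{G'}\theta$ has a unique irreducible subrepresentation $L(\theta)$, and every irreducible non-tempered representation of $G'$ is of this form.

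By Frobenius reciprocity, a symmetry breaking operator $A:\pi\to\Ind_{P'_e}^{G'}\theta$ is given by $Aw(g)=\ell(\pi(g)w)$ for a $P_e'$-map $\ell:\pi\to\theta\otimes\delta_{P_e'}^{1/2}$. We consider those $\ell$ which factor through $\pi_{N_e}$. The operator $A$ then maps $\pi$ to a representation of $G$ induced from $P_e$ and restricts to the closed orbit $P'_e\backslash G'\subseteq P_e\backslash G$.

\begin{theorem}\label{thm:ClosedOrbit}
Suppose that $\ell\neq0$ vanishes on $\pi(N_e)$. Then $A$ is tempered, so $L(\theta)$ is unitarizable and weakly contained in $\calH|_{G'}$. Suppose in addition that every cocharacter $\lambda\neq0$ of $S'$ with $\langle e,\lambda\rangle=0$ satisfies one of the following:
\begin{enumerate}[(a)]
\item all eigenvalues of $\lambda(\varpi)$ on the normalized Jacquet module of $\theta_0$ for $M_e'\cap P'_\lambda$ have absolute value $<1$;
\item $M_e\cap N_\lambda\subseteq G'$.
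\end{enumerate}
Then $A$ is square-integrable, its image is $L(\theta)$, and $L(\theta)$ is a direct summand of $\calH|_{G'}$.
\end{theorem}

\begin{proof}
Fix a cocharacter $\lambda_0\neq0$. The space $A(\pi^{\lambda_0})$ is a $P'_{\lambda_0}$-stable space of sections over $P'_e\backslash G'$. Filter it by supports, according to the $P'_{\lambda_0}$-orbits. These orbits have representatives $g$ normalizing $S'$. Put $\lambda=g\lambda_0$. The values of our sections at $g$ form the space $\ell(\pi^\lambda)$. So the graded piece for $g$ embeds into the representation of $P'_{\lambda_0}$ compactly induced from this space. By exactness of the Jacquet functor and the geometric lemma \cite[Theorem 5.2]{BZ77}, each eigenvalue of $\lambda_0(\varpi)$ on the image of $A(\pi^{\lambda_0})$ in the Jacquet module is, for one of these $\lambda$, an eigenvalue of $\lambda(\varpi)$ on
$$ J_\lambda=\mbox{the image of $\ell(\pi^\lambda)$ in the normalized Jacquet module of $\theta$ for $M_e'\cap P'_\lambda$.} $$

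If $\langle e,\lambda\rangle>0$, then $\pi^\lambda\subseteq\pi(N_e)$ and $J_\lambda=0$. Otherwise, (J3) applied to $\theta_0$ bounds the eigenvalues on $J_\lambda$ by $q^{\langle e,\lambda\rangle}\leq1$. So $A$ is tempered. Its image is non-zero and thus contains $L(\theta)$, and Theorem~\ref{thm:Main}~(1) applies.

An eigenvalue of absolute value one requires $\langle e,\lambda\rangle=0$ and is excluded in case (a). In case (b) put $\mu=e+\varepsilon\lambda$ with $\varepsilon>0$ small. Then $N_\mu=(M_e\cap N_\lambda)N_e=(M'_e\cap N'_\lambda)N_e$. So the composition of $\ell$ with the projection to the Jacquet module of $\theta$ vanishes on $\pi(N_\mu)$. Since $\langle\mu,\lambda\rangle>0$, we get $J_\lambda=0$. Hence $A$ is square-integrable. Its image is semisimple by Theorem~\ref{thm:Main}~(1), so it equals $L(\theta)$.
\end{proof}

\begin{corollary}\label{cor:RankOne}
Let $G'$ be semisimple of split rank one. A non-tempered representation $L(\theta)$ is a direct summand of $\calH|_{G'}$ with multiplicity
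$$ \dim\Hom_{M'_e}\big(\pi_{N_e},\theta\otimes\delta_{P'_e}^{1/2}\big). $$
The support consists of these summands and the closure of the set of irreducible tempered quotients of $\pi|_{G'}$.
\end{corollary}

\begin{proof}
Distinct points of $\partial\calB'$ are opposite, so $\pi^\lambda=\pi(N_\lambda)$. Let $\lambda$ be a cocharacter in the direction of $e$. It acts on $\theta$ by a scalar of absolute value $>1$, so for a tempered operator $\pi\to L(\theta)$ the map $\ell$ vanishes on $\pi(N_e)$. Conversely, by Theorem~\ref{thm:ClosedOrbit} every such $\ell$ gives a square-integrable operator into $L(\theta)$, the additional hypothesis being empty. Now apply Theorem~\ref{thm:Main} and Corollary~\ref{cor:Tempered}. The non-tempered summands have no limit points: $\lambda(\varpi)$ has finitely many eigenvalues on $\pi_{N_e}$ and $M'_e/\lambda(\varpi)^{\mathbb Z}$ is compact, so only finitely many of them lie in each Bernstein component.
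\end{proof}

\begin{example}
Let $(G,G')=(\PGL(2,\EE),\PGL(2,\FF))$, and let $\pi$ be the complementary series representation induced from $\chi_s$, with $\chi^2=1$ and $0<s<\frac12$, in the notation of \cite{CF23}. Its Jacquet module gives $\theta=\chi_{\pm s}|_{\FF^\times}\cdot|\cdot|_\FF^{1/2}$, with real exponents $\frac12\pm2s$. So there is no non-tempered constituent for $s\leq\frac14$. For $s>\frac14$ there is exactly one, the summand found in \cite[Theorem 6.1]{CF23}. All unitary principal series are in the support, since they are smooth quotients by \cite[Theorem C]{CF23}. The discrete series summands are exactly the smooth quotients determined by Prasad \cite{Pra92}, each with multiplicity one.
\end{example}

\section{Application: Orthogonal and unitary groups}\label{sec:Classical}

Let $\EE=\FF$ or a quadratic extension of $\FF$. Let $V$ be a quadratic resp.\ Hermitian space over $\EE$ and $V'\subseteq V$ a non-degenerate hyperplane. Write $G(V)$ for $\SO(V)$ resp.\ $\upU(V)$, and put $(G,G')=(G(V),G(V'))$. We use the standard inner product on cocharacters. For irreducible tempered representations $\rho_i$ of $\GL(n_i,\EE)$ and $\pi_0$ of a smaller group of the same type, and for $x_1>\dots>x_k>0$, let $L(\rho_1,x_1;\dots;\rho_k,x_k;\pi_0)$ be the unique irreducible subrepresentation of
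$$ \rho_1|\det|_\EE^{-x_1}\times\dots\times\rho_k|\det|_\EE^{-x_k}\rtimes\pi_0. $$
Every irreducible representation is of this form, up to conjugation by the full orthogonal group in the even orthogonal case.

\subsection{Constituents with shifted Langlands data}

Let $\pi=L(\rho_1,x_1;\dots;\rho_k,x_k;\pi_0)$ be unitary. Fix $j$ with $x_j>\frac12$ such that $n_1+\dots+n_j$ is at most the Witt index of $V'$. We may then assume that the flag of the first $j$ blocks lies in $V'$. Let $V_j'\subseteq V_j$ be the spaces that remain after removing the corresponding hyperbolic planes. Put $\pi_j=L(\rho_{j+1},x_{j+1};\dots;\rho_k,x_k;\pi_0)$, a representation of $G(V_j)$ which we do not assume to be unitary.

\begin{theorem}\label{thm:Classical}
Let $\tau_0$ be an irreducible tempered representation of $G(V_j')$ such that $\Hom_{G(V_j')}(\pi_j,\tau_0)\neq0$. Then
$$ \tau=L(\rho_1,x_1-\tfrac12;\dots;\rho_j,x_j-\tfrac12;\tau_0) $$
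is unitarizable and weakly contained in $\calH|_{G'}$. If $G(V'_j)$ has compact center and $\tau_0$ is square-integrable, then $\tau$ is a direct summand of $\calH|_{G'}$.
\end{theorem}

\begin{proof}
Let $P\subseteq G$ be the stabilizer of the flag and $P'=P\cap G'$. By induction in stages, $\pi$ embeds into the representation induced from $\bigotimes_{i\leq j}\rho_i|\det|_\EE^{-x_i}\otimes\pi_j$. This representation of the Levi factor is irreducible, so it is a quotient of the normalized Jacquet module of $\pi$. Since $\dim V=\dim V'+1$, the ratio $\delta_P/\delta_{P'}$ equals $|\det|_\EE$ on each general linear block. Composing with $\pi_j\to\tau_0$ we obtain a non-zero map $\ell:\pi\to\theta\otimes\delta_{P'}^{1/2}$ with
$$ \theta=\bigotimes_{i\leq j}\rho_i|\det|_\EE^{-(x_i-1/2)}\otimes\tau_0, $$
and $\ell$ factors through the Jacquet module for $P$. The numbers $x_i-\frac12$ are positive and strictly decreasing, so the exponent $e$ of $\theta$ satisfies $P_e=P$. The first assertion now follows from Theorem~\ref{thm:ClosedOrbit}.

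For the second, let $\langle e,\lambda\rangle=0$. If $\lambda$ has a non-zero component in $G(V_j')$, then (a) holds by (J3). Otherwise $M_e\cap N_\lambda$ lies in the general linear blocks, which belong to $G'$, and (b) holds.
\end{proof}

\begin{remark}
If all remaining exponents are less than $\frac12$, then $\pi_j$ has a generic $L$-parameter. In this case the possible $\tau_0$ are given by the root number recipe of the Gan--Gross--Prasad conjecture, proved for generic parameters in \cite{MW12} and \cite[Section 9]{GI16}.
\end{remark}

Put $\kappa(\pi)=\sum_in_ix_i$, and similarly for representations of $G'$. The next result shows that Theorem~\ref{thm:Classical}, with $j$ the last index such that $x_j>\frac12$, gives the least tempered constituents possible. Its proof is the spectral radius argument of Cowling--Haagerup--Howe \cite{CHH88}.

\begin{proposition}\label{prop:Bound}
Every $\tau$ in the support of $\calH|_{G'}$ satisfies $\kappa(\tau)\leq\sum_in_i\max(x_i-\frac12,0)$.
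\end{proposition}

\begin{proof}
Let $m$ be the Witt index of $V'$. Let $y_1\geq\dots\geq y_m$ be the first $m$ terms of the sequence which lists each $\max(x_i-\frac12,0)$ exactly $n_i$ times, followed by zeros. Let $\varphi$ be the sum of the positive $K_o$-spherical functions of $G'$ with real parameters $(\pm y_1,\dots,\pm y_m)$, over all signs. Then $\varphi(g^{-1})=\varphi(g)$. For $t=\lambda(\varpi)$ with $\lambda=(\lambda_1,\dots,\lambda_m)\in C$, the value $\varphi(t)$ agrees with $\delta(t)^{1/2}|\varpi|_\EE^{-\sum y_i|\lambda_i|}$ up to factors of polynomial growth. The matrix coefficients of $\pi$ satisfy the corresponding upper bound on $G$ with the exponents $x_i$. As the two modulus characters differ by $|\varpi|_\EE^{\sum|\lambda_i|}$, their restrictions to $G'$ are $O(\varphi(g)(1+|go|)^d)$ for some $d$.

Let $f\in C_c^\infty(G')$ and $|f|\leq f_0$ with $f_0\in C_c(K_o\backslash G'/K_o)$. Spherical functions are characters of this convolution algebra. So for $w\in\pi$,
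$$ \langle\pi(f^**f)^nw,w\rangle=O\Big(n^d\Big(\int f_0\varphi\Big)^{2n}\Big)\qquad(n\to\infty). $$
The spectral theorem gives $\|\pi(f)\|\leq\int f_0\varphi$, and the same bound holds for $\|\tau(f)\|$. For $K'\subseteq K_o$ we have $e_{K'}ge_{K'}\leq[K_o:K']^2e_{K_o}ge_{K_o}$ as measures. Hence all smooth matrix coefficients of $\tau$ are $O(\varphi)$. Apply (J1) with $\lambda$ equal to $1$ on all general linear blocks in the Langlands data of $\tau$ and $0$ elsewhere. On $r_\lambda(\tau)$ there is an eigenvalue of absolute value $|\varpi|_\EE^{-\kappa(\tau)}$, so $\kappa(\tau)\leq\sum y_i$.
\end{proof}

In particular, if all $x_i\leq\frac12$, the support is the closure of the set of irreducible tempered quotients of $\pi|_{G'}$.

\subsection{Representations of Arthur type}

We now use the local Langlands correspondence for these groups and their pure inner forms, as in \cite{GGP20}. Write an Arthur parameter of $G$ as $\psi=\bigoplus_{b\geq1}\phi_b\boxtimes S_b$ with $\phi_b$ tempered. The members of the associated $L$-packet are unitary. Their Langlands data consist of the blocks with parameter $\phi_b$ and exponents $\frac{b-1}2,\frac{b-3}2,\ldots>0$, and a tempered part with parameter $\bigoplus_{b\ \mathrm{odd}}\phi_b$. For the problem $\Hom_{G'}(\pi|_{G'},\tau)$, a pair $(\psi,\psi')$ is \emph{relevant} if there are decompositions $\phi_b=\phi_b^+\oplus\phi_b^-$ and a tempered $\phi'$ with
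\begin{equation}\label{eq:Relevant}
\psi'=\phi'\oplus\bigoplus_{b\geq1}\big(\phi_b^+\boxtimes S_{b+1}\oplus\phi_b^-\boxtimes S_{b-1}\big).
\end{equation}
We need the following result \cite[Theorem 1.2]{CCW26}, which holds under the properties of Arthur packets specified there: \emph{the Vogan $L$-packet of a relevant pair contains representations $\pi$, $\tau$ of a relevant pure inner form of $(G,G')$ with $\Hom_{G'}(\pi|_{G'},\tau)\neq0$.}

\begin{corollary}\label{cor:Arthur}
Let $(\psi,\psi')$ be relevant. The following are equivalent:
\begin{enumerate}
\item The Vogan $L$-packet contains representations $\pi$, $\tau$ of a relevant pure inner form such that $\tau$ is weakly contained in $\calH|_{G'}$.
\item $\psi'=\phi'\oplus\bigoplus_b\phi_b\boxtimes S_{b-1}$ with $\phi'$ tempered.
\end{enumerate}
If (2) holds and $\phi'\oplus\bigoplus_{b\ \mathrm{even}}\phi_b$ is a discrete parameter, $\tau$ can be taken to be a direct summand.
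\end{corollary}

\begin{proof}
Let $s_b$ be the sum of the positive terms of $\frac{b-1}2,\frac{b-3}2,\ldots$, with $s_0=0$. Then $s_{b+1}>s_{b-1}$ for all $b\geq1$. By \eqref{eq:Relevant},
$$ \kappa(\tau)=\sum_b\big(s_{b+1}\dim\phi_b^++s_{b-1}\dim\phi_b^-\big), $$
while the bound in Proposition~\ref{prop:Bound} is $\sum_bs_{b-1}\dim\phi_b$. So (1) forces $\phi_b^+=0$ for all $b$, which is (2).

Assume (2). Put $\phi_{\mathrm{ev}}=\bigoplus_{b\ \mathrm{even}}\phi_b$ and $\phi_{\mathrm{odd}}=\bigoplus_{b\ \mathrm{odd}}\phi_b$. Deleting the blocks with exponent $>\frac12$ from the Langlands data of $\psi$ leaves those of $\psi_\flat=\phi_{\mathrm{ev}}\boxtimes S_2\oplus\phi_{\mathrm{odd}}$. The tempered part of $\psi'$ has parameter $\phi_{\mathrm{ev}}\oplus\phi'$, and $(\psi_\flat,\phi_{\mathrm{ev}}\oplus\phi')$ is a relevant pair for spaces $V_j'\subseteq V_j$ of codimension one. By \cite{CCW26} its packet contains a pair $(\pi_j,\tau_0)$ with $\Hom_{G(V_j')}(\pi_j,\tau_0)\neq0$.

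Restoring the deleted blocks gives a unitary representation $\pi$ in the $L$-packet of $\psi$. The representation $\tau$ of Theorem~\ref{thm:Classical} has the blocks $\phi_b$ with exponents $\frac{b-2}2,\frac{b-4}2,\ldots>0$, so it lies in the $L$-packet of $\psi'$. That theorem gives (1) and the last assertion. If no block was deleted, we use Corollary~\ref{cor:Tempered} instead.
\end{proof}

\end{document}
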